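\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cov}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{A distortion theorem for connected sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the analogue of Gowers' $c_0$ theorem fails on every non-trivial connected subset of $\ell_p$, $1\le p<\infty$, and of any Banach space with an unconditional basis and finite cotype. We also show that no non-trivial connected subset of $\ell_2$ which is closed under spreading is oscillation stable as a metric space. The argument is elementary, and the Odell--Schlumprecht distortion theorem is the special case of the unit sphere.
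\end{abstract}

\maketitle

\section{Introduction}

For a real-valued function $f$ defined on a set $Y$, put
$$\osc(f,Y):=\sup\{|f(x)-f(y)|: x,y\in Y\}.$$
Gowers \cite{G} showed that every Lipschitz function on the unit sphere of $c_0$ has arbitrarily small oscillation on the sphere of some block subspace. This is an approximate pigeonhole principle on a \emph{connected} set. It rests on his $\mathrm{FIN}_{\pm k}$ theorem, which Kawach \cite{K} extended to colourings of infinite block sequences. The original goal of the subject was to decide whether such a principle holds in Hilbert space. For the unit sphere the answer is negative.

\begin{thm}[Odell--Schlumprecht \cite{OS}]\label{os}
For $1\le p<\infty$ there are a Lipschitz function $f:S_{\ell_p}\to\R$ and $\ep>0$ such that $\osc(f,S_Y)\ge\ep$ for every infinite-dimensional subspace $Y$ of $\ell_p$.
\end{thm}

This leaves open whether a Ramsey theory like that of $c_0$ can live on some other connected subset of $\ell_p$. There are sets which come arbitrarily close. By Ramsey's theorem, the pigeonhole principle holds on
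\begin{equation}\label{johnson}
\{n^{-1/p}\one_F : |F|=n\}\subseteq S_{\ell_p},
\end{equation}
and any two points of this set can be joined within it by steps of length $(2/n)^{1/p}$. We show that, nevertheless, connectedness alone forces distortion.

We need some terminology. Write $\omega=\{0,1,\dots\}$ and $\N=\omega\setminus\{0\}$. Let $E$ be a real Banach space with an unconditional basis $(e_i)_{i<\omega}$, and regard its vectors as functions on $\omega$. An operator $V$ on $E$ is \emph{disjoint} if the vectors $Ve_i$ have pairwise disjoint supports, as happens when they form a block sequence. A \emph{semigroup of embeddings} of a set $X\subseteq E$ is a family $\E$ of linear operators on $E$, containing the identity and closed under composition, such that for some constant $K\ge1$
$$VX\subseteq X\quad\text{and}\quad K^{-1}\|x\|\le\|Vx\|\le K\|x\|\qquad(V\in\E,\ x\in E).$$
We call $X$ \emph{$\E$-oscillation stable} if for every bounded Lipschitz $f:X\to\R$ and every $\ep>0$ there is $V\in\E$ with $\osc(f,VX)<\ep$. Formulations of this kind, in terms of a semigroup action, appear in \cite{KPT} and \cite{BRHK}. Finally, $X$ is \emph{well-chained} if for every $\delta>0$ any two of its points are joined by a finite sequence in $X$ with steps shorter than $\delta$. Every connected set is well-chained.

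\begin{thm}\label{main}
Let $E$ be a Banach space with an unconditional basis and finite cotype, and let $X\subseteq E$ be well-chained with at least two points. Then $X$ is not $\E$-oscillation stable for any semigroup $\E$ of disjoint embeddings of $X$.
\end{thm}

Gowers' theorem shows that the cotype assumption cannot be dropped. The sets \eqref{johnson} show that no fixed $\delta$ can replace ``every $\delta$'' in the hypothesis on $X$.

In Hilbert space we obtain a purely metric conclusion. A \emph{spread} is an operator $e_i\mapsto e_{n_i}$ with $n_0<n_1<\dots$.

\begin{thm}\label{hilbert}
Let $X\subseteq\ell_2$ be well-chained, closed under spreads, and have at least two points. Then there are a bounded Lipschitz $f:X\to\R$ and $\ep>0$ such that $\osc(f,Y)\ge\ep$ for every $Y\subseteq X$ which is isometric to $X$.
\end{thm}

The closest earlier work is \cite{OS}. There, sets which come close to every subspace are transported to $S_{\ell_p}$ from Schlumprecht's space \cite{Sc} by a uniform homeomorphism. That argument forms long averages of blocks. These are not available in our setting, since $X$ need not contain even the sphere of a two-dimensional subspace. Our proof does not use Theorem \ref{os} or the homeomorphism. It does borrow two ideas. The depth functions of Section 4 are, in essence, the exponents of the norming functionals of Johnson's modification \cite{J} of Tsirelson's space \cite{T,FJ}. Minimizing their integral is a discrete form of the entropy method of \cite{OS}.

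The results bear on Sauer's question of which metric spaces are oscillation stable \cite{Sa}, and on Pestov's request for a geometric explanation of Theorem \ref{os} \cite{P}. We have not been able to remove closure under spreads from Theorem \ref{hilbert}. Also, the proofs are by contradiction and do not single out the function $f$.

Section 2 isolates a proposition from which both theorems follow. In Section 3 we relabel the coordinates of each vector, so that every copy $VX$ contains vectors whose tail has a prescribed size and is dominated by boundedly many vectors from arbitrarily deep subcopies. This replaces the averages of blocks, and it is where connectedness is used. In Section 4 we show that oscillation stability forces a rigidity property with respect to depth functions. In Section 5 we show that the two facts are incompatible and derive the theorems.

\section{Large sets and chains}

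A space with an unconditional basis and cotype $q<\infty$ satisfies a lower $q$-estimate \cite[Section 1.f]{LT}. Make the basis $1$-unconditional, and then pass to the equivalent norm $\sup(\sum_j\|x\one_{A_j}\|^q)^{1/q}$, where the supremum is over finite partitions $(A_j)$ of $\omega$. We may therefore assume throughout that the basis is normalized and $1$-unconditional, and that
\begin{equation}\label{lower}
\|x+y\|^q\ge\|x\|^q+\|y\|^q\quad\text{for disjointly supported $x,y$.}
\end{equation}

Let $\E$ be a semigroup of embeddings of $X$. For $V,W\in\E$ write $W\le V$ if $W\in V\E$; in this case $WX\subseteq VX$.

\begin{defi}
A set $U\subseteq X$ is \emph{large below $V$} if for every $V'\le V$ there is $W\le V'$ with $WX\subseteq U$. It is \emph{large} if it is large below the identity. A set $P\subseteq X$ is \emph{asymptotic below $V$} if it meets $WX$ for every $W\le V$.
\end{defi}

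The following facts are immediate. The sets which are large below $V$ form a filter, and they remain large below every $W\le V$. If $U$ is large below $V$, then $X\cap V^{-1}U$ is large. If in addition $P$ is asymptotic below $V$, then so is $P\cap U$. If $U$ is not large below $V$, then $X\setminus U$ is asymptotic below some $W\le V$.

\begin{prop}\label{key}
The following conditions cannot all hold.
\begin{enumerate}[\rm(A)]
\item $X$ is well-chained, has at least two points and is $\E$-oscillation stable.
\item For all $i<\omega$ and $\ep>0$, the set $\{x\in X:|x(i)|<\ep\}$ is large.
\item There is a semigroup $\D$ of disjoint embeddings of $E$ such that for all $V\in\E$ and $\ep>0$ there are $W\le V$ and $D\in\D$ with $\|W-D\|<\ep$.
\end{enumerate}
\end{prop}

We begin with two consequences of (A). The metric
$$d(x,y):=\sup_{V\in\E}\|Vx-Vy\|$$
lies between $\|x-y\|$ and $K\|x-y\|$, and no member of $\E$ increases it. The \emph{$\delta$-enlargement} of $B\subseteq X$ is $(B)_\delta:=\{y\in X:d(y,B)<\delta\}$.

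\begin{lem}\label{pigeon}
Assume {\rm(A)}. If $P$ is asymptotic below $V$ and $\delta>0$, then $(P)_\delta$ is large below $V$.
\end{lem}

\begin{proof}
Given $V'\le V$, let $f(x):=\min\{\delta,d(V'x,P)\}$ and choose $W\in\E$ with $\osc(f,WX)<\delta$. Since $V'WX$ meets $P$, the function $f$ vanishes somewhere on $WX$. Hence $V'WX\subseteq(P)_\delta$.
\end{proof}

The next lemma is a variant of the standard fact that unbounded metric spaces are divisible (see \cite{DLPS}).

\begin{lem}\label{bounded}
Assume {\rm(A)}, and let $x_0\in X$ and $\delta>0$. Then some $VX$, with $V\in\E$, is contained in a set obtained from $\{x_0\}$ by finitely many $\delta$-enlargements. In particular, $X$ is bounded.
\end{lem}

\begin{proof}
Let $g(x)$ be the infimum of the total $d$-lengths of chains in $X$ from $x_0$ to $x$ whose steps have $d$-length less than $\delta$. If $d(x,y)<\delta$ then $|g(x)-g(y)|\le d(x,y)$, so $\sin g$ is Lipschitz. Choose $V$ with $\osc(\sin g,VX)<1$. As $VX$ is well-chained, $g(VX)$ is dense in an interval, and this interval must be bounded. Say $g<L$ on $VX$.

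For $x\in VX$, take such a chain of length less than $L$ with as few steps as possible. Any two consecutive steps have total length at least $\delta$, so there are at most $2L/\delta+1$ steps. Thus $VX$ is as required. Since $V$ is bounded below, $X$ is bounded.
\end{proof}

From now until Proposition \ref{key} is proved, we assume (A)--(C), with the same constant $K$ for $\E$ and $\D$. After scaling, $X$ lies in the unit ball.

We will use two further ways of measuring a vector. The first is
$$m(x):=\inf_{D\in\D}\|Dx\|^q.$$
It is an increasing function of $|x|$, it is superadditive on disjointly supported vectors by \eqref{lower}, and
\begin{equation}\label{mass}
K^{-q}\|x\|^q\le m(x)\le\|x\|^q,\qquad m(Dx)\ge m(x)\quad(D\in\D).
\end{equation}
As $m^{1/q}$ is $K$-Lipschitz, $m$ is $C$-Lipschitz on the ball of radius $K$, where $C:=qK^q$.

For the second, given $y\in X$ fix a positive functional $y^*$ of norm at most $1$ with $y^*(|y|)=\|y\|$. Then $\nu_y(A):=y^*(|y|\one_A)$ is a measure on $\omega$ of total mass at most $1$. Using $\|y\|\le1$ and \eqref{lower},
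\begin{equation}\label{control}
\nu_y(A)\ge\|y\|-\|y\one_{\omega\setminus A}\|\ge\frac{\|y\|^q-\|y\one_{\omega\setminus A}\|^q}{q}\ge\frac{\|y\one_A\|^q}{q}.
\end{equation}

\section{A random labelling of the coordinates}

For $y\in X$, a non-empty $U\subseteq X$ and $M\in\N$, let $\Cov(y,U,M)$ be the family of all $A\subseteq\omega$ for which there are $z_1,\dots,z_M\in U$, repetitions allowed, with
$$|y|\le|z_1|+\dots+|z_M|\quad\text{on $A$}.$$
For non-empty $B\subseteq X$ define
\begin{align*}
s(B,U,M)&:=\sup\{m(y\one_A):y\in B,\ A\in\Cov(y,U,M)\},\\
s(B)&:=\sup_{M\in\N}\ \inf_{U\text{ large}}s(B,U,M).
\end{align*}

Fix a countable dense set $X_0\subseteq X$. For rational $\delta>0$ and $h<\omega$, let $\B(\delta,h)$ consist of the sets obtained by $h$ successive $\delta$-enlargements from a ball $(\{x\})_r$, where $x\in X_0$ and $r\in(0,\delta)$ is rational. Members of $\E$ do not increase $d$, and there is always room to increase $r$. Therefore
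\begin{equation}\label{balls}
\text{if $B\in\B(\delta,h)$ and $V\in\E$, then $VB\subseteq B'$ for some $B'\in\B(\delta,h)$.}
\end{equation}
Put $\sigma(\delta,h):=\sup\{s(B):B\in\B(\delta,h)\}$ and $c:=(\diam X/3K^2)^q>0$, where the diameter is taken in the norm.

\begin{lem}\label{dense}
The closure of the set of all numbers $\sigma(\delta,h)$ contains $[0,c]$.
\end{lem}

\begin{proof}
First, $s(\{x\})=0$ for each $x\in X$. Indeed, given $M$ and a finite $I\subseteq\supp x$, the set $U$ of all $z\in X$ with $|z(i)|<|x(i)|/M$ for $i\in I$ is large by (B), and every member of $\Cov(x,U,M)$ misses $I$.

Next, $s((B)_\delta)\le s(B)+C\delta$ for all $B$ and $\delta$. To see this, let $y\in B$, $y'\in X$, $d(y,y')<\delta$ and $A'\in\Cov(y',U,M)$. The set $A:=\{i\in A':|y(i)|\le2|y'(i)|\}$ belongs to $\Cov(y,U,2M)$, and $|y'\one_{A'}-y\one_A|\le|y'-y|$ coordinatewise. Hence $s((B)_\delta,U,M)\le s(B,U,2M)+C\delta$. It follows that
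$$\sigma(\delta,0)\le C\delta\quad\text{and}\quad\sigma(\delta,h+1)\le\sigma(\delta,h)+C\delta.$$

It remains to show that for each $\delta$ there is $h$ with $\sigma(\delta,h)\ge c$. By Lemma \ref{bounded} there are $h$, $B\in\B(\delta,h)$ and $V$ with $VX\subseteq B$. If $U$ is large then $U\cap B$ contains some $WX$, and hence a vector $y$ with $\|y\|\ge\diam X/3K$. Since $\omega\in\Cov(y,U,1)$, \eqref{mass} gives $s(B)\ge c$.
\end{proof}

We now choose members of $\Cov(y,U,M)$ so that different vectors make nearly the same choice where they overlap.

\begin{lem}\label{choice}
For every $\ep>0$ there are $J,M\in\N$ with the following property. For every non-empty $U\subseteq X$ there are sets $A_j(y)\in\Cov(y,U,M)$, for $j<J$ and $y\in X$, such that $A_j(y)=\omega$ when $y\in U$, and
$$\frac1J\sum_{j<J}\big\|(|y|\wedge|z|)\one_{A_j(y)\triangle A_j(z)}\big\|\le\ep\qquad(y,z\in X).$$
\end{lem}

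\begin{proof}
Take $J$ with $1/J+(2q/J)^{1/q}\le\ep/2$, and let $M:=(J+1)^J$. The numbers
$$a_y(j):=\sup\{\nu_y(A):A\in\Cov(y,U,(J+1)^j)\}\qquad(j\le J)$$
increase with $j$ and lie in $[0,1]$. Choose $A_j(y)\in\Cov(y,U,(J+1)^j)$ with $\nu_y(A_j(y))\ge a_y(j)-1/J$, taking $A_j(y)=\omega$ when $y\in U$.

Given $y,z\in X$, let $G:=\{i:|z(i)|\le J|y(i)|\}$. Then $A_j(z)\cup(A_j(y)\cap G)$ belongs to $\Cov(z,U,(J+1)^{j+1})$, so
$$\nu_z\big((A_j(y)\cap G)\setminus A_j(z)\big)\le a_z(j+1)-a_z(j)+1/J.$$
The average of the right side over $j<J$ is at most $2/J$. Outside $G$ we have $|y|\le|z|/J$. So \eqref{control} and Jensen's inequality give
$$\frac1J\sum_{j<J}\big\|(|y|\wedge|z|)\one_{A_j(y)\setminus A_j(z)}\big\|\le\frac1J+\Big(\frac{2q}{J}\Big)^{1/q}\le\frac\ep2.$$
Now interchange $y$ and $z$ and add.
\end{proof}

List the members of all the families $\B(\delta,h)$ as $B_0,B_1,\dots$. Let $J_k,M_k$ be given by Lemma \ref{choice} for $\ep=2^{-k}$. By the definition of $s$ and by (B), there are large sets $U_0\supseteq U_1\supseteq\dots$ such that
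\begin{align}
s(B_l,U_k,M_k)&\le s(B_l)+2^{-k}&&(l\le k),\label{upper}\\
|z(i)|&\le2^{-k}/M_k&&(z\in U_k,\ i\le k).\label{escape}
\end{align}
Apply Lemma \ref{choice} to $U_k$ to get sets $A^k_j(y)$. Choose $j_k<J_k$ uniformly at random, independently for $k<\omega$, and put $T_k(y):=A^k_{j_k}(y)$. The same indices $j_k$ are used for all $y$.

\begin{defi}
The \emph{label} of $i\in\supp y$ is $\lambda_y(i):=\min\{k:i\notin T_k(y)\}$, which exists by \eqref{escape}. For a set of labels $S\subseteq\omega$, let $y_S:=y\one_{\lambda_y^{-1}(S)}$ and
$$\varphi_y(S):=\Ex\|y_S\|,\qquad m_y(S):=\Ex\,m(y_S),\qquad\mu_y(S):=\Ex\,\nu_y(\lambda_y^{-1}(S)).$$
\end{defi}

All three set functions are increasing. Moreover $\varphi_y$ is subadditive, $m_y$ is superadditive on disjoint sets, and $\mu_y$ is a measure of total mass at most $1$. By \eqref{mass}, \eqref{control} and Jensen's inequality,
\begin{equation}\label{compare}
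m_y\le\varphi_y,\qquad\varphi_y^q\le K^qm_y,\qquad\varphi_y^q\le q\mu_y.
\end{equation}
If $y\in U_k$ then $T_l(y)=\omega$ for all $l\le k$. Using Lemma \ref{choice} for $l>k$, we get
\begin{equation}\label{agree}
\varphi_y([0,k])=0\quad\text{and}\quad\Ex\big\|(|y|\wedge|z|)\one_{\{\lambda_y\ne\lambda_z\}}\big\|\le2^{-k}\qquad(y,z\in U_k).
\end{equation}

\begin{cor}\label{transfer}
Let $P$ be asymptotic below $V$ and let $\ep>0$. Then the set of all $y\in X$ for which some $z\in P$ satisfies
$$|\varphi_y(S)-\varphi_z(S)|<\ep\quad\text{and}\quad|m_y(S)-m_z(S)|<\ep\quad\text{for all $S\subseteq\omega$}$$
is large below $V$.
\end{cor}

\begin{proof}
For $y,z\in U_k$, \eqref{agree} gives $\Ex\big\||y_S|-|z_S|\big\|\le\|y-z\|+2^{-k}$. So if $C(\delta+2^{-k})<\ep$, the set in question contains $U_k\cap(P\cap U_k)_\delta$. Apply Lemma \ref{pigeon}.
\end{proof}

The next lemma is the purpose of the labelling. The order of its quantifiers is essential: $M$ does not depend on $V$, and $n$ does not depend on $U$.

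\begin{lem}\label{cut}
For all $t\in[0,c]$ and $\ep>0$ there is $M\in\N$ such that for every $V\in\E$ there is $n\in\N$ with the following property. Whenever $U$ is large below $V$, there are $y\in VX$ and $z_1,\dots,z_M\in U$ such that
\begin{enumerate}[\rm(i)]
\item $|m_y([n,\infty))-t|<\ep$, and
\item $\varphi_y(S)\le\sum_{r=1}^M\varphi_{z_r}(S)+\ep$ for every $S\subseteq[n,\infty)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma>0$ be so small that $\gamma':=(2+3C)\gamma$ satisfies $\gamma'<\ep$ and $2\gamma+K(\gamma')^{1/q}\le\ep$. By Lemma \ref{dense} there is $\sigma=\sigma(\delta,h)$ with $|\sigma-t|\le\gamma$. Choose $B\in\B(\delta,h)$ and $M$ such that
\begin{equation}\label{extremal}
s(B,U',M)>\sigma-\gamma\quad\text{for every large $U'$.}
\end{equation}

Let $V$ be given, and take $k$ with $M2^{-k}\le\gamma$. Since $U_k$ is large, (C) provides $W\le V$ and $D\in\D$ with $WX\subseteq U_k$ and $\|W-D\|\le\gamma/(M+1)$. By \eqref{balls}, $WB\subseteq B_l$ for some $B_l\in\B(\delta,h)$. Fix $n>\max\{k,l\}$. Every coordinate of a vector $y$ with label at least $n$ lies in $T_{n-1}(y)$, so \eqref{upper} yields
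\begin{equation}\label{tail}
m_y([n,\infty))\le\sigma+\gamma\qquad(y\in WB).
\end{equation}

Now let $U$ be large below $V$. Then $U':=X\cap W^{-1}(U\cap U_n)$ is large. By \eqref{extremal} there are $x\in B$, $A\subseteq\omega$ and $x_1,\dots,x_M\in U'$ such that $m(x\one_A)>\sigma-\gamma$ and $|x|\le\sum_r|x_r|$ on $A$. Put
$$y:=Wx,\qquad z_r:=Wx_r,\qquad A':=\bigcup_{i\in A}\supp De_i,\qquad v:=y\one_{A'}.$$
We show that $v$ is almost all of the tail $y_{[n,\infty)}$. As $D$ is disjoint, $(Dx)\one_{A'}=D(x\one_A)$, and $|Dx|\le\sum_r|Dx_r|$ on $A'$. The first fact and \eqref{mass} give $m(v)\ge\sigma-(1+C)\gamma$. The second gives
$$|v|\le\sum_r|y|\wedge|z_r|+|y-Dx|+\sum_r|z_r-Dx_r|,$$
where the last $M+1$ terms have total norm at most $\gamma$. Write $v_S:=y_S\one_{A'}$. Since $y$ and the $z_r$ lie in $U_k$, it follows from \eqref{agree} that
\begin{equation}\label{dominate}
\Ex\|v_S\|\le\sum_r\varphi_{z_r}(S)+2\gamma\qquad(S\subseteq\omega).
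\end{equation}
Each $z_r$ also lies in $U_n$, so $\Ex\|v_{[0,n)}\|\le2\gamma$. Consequently
$$m_y([n,\infty))\ge\Ex\,m(v_{[n,\infty)})\ge\sigma-(1+3C)\gamma.$$
Together with \eqref{tail} this proves (i).

The vector $u:=y_{[n,\infty)}-v_{[n,\infty)}$ is disjoint from $v_{[n,\infty)}$. By superadditivity, the same two estimates give $\Ex\,m(u)\le\gamma'$, and so $\Ex\|u\|\le K(\gamma')^{1/q}$. For $S\subseteq[n,\infty)$ we have $|y_S|\le|v_S|+|u|$, and (ii) follows from \eqref{dominate}.
\end{proof}

\section{Depth functions and rigid vectors}

Let $\T$ be the smallest family of functions $\omega\to\omega\cup\{\infty\}$ which satisfies the following two rules.
\begin{enumerate}[(T1)]
\item For each $k<\omega$, the function equal to $0$ at $k$ and to $\infty$ elsewhere is in $\T$.
\item If $k\in\N$ and $w_1,\dots,w_k\in\T$, then the function equal to $1+\min_jw_j$ on $[k,\infty)$ and to $\infty$ on $[0,k)$ is in $\T$.
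\end{enumerate}
We call the members of $\T$ \emph{depth functions}. For each of them fix one way of obtaining it from a rule. We call $k$ its \emph{index}, and in case (T2) we call $w_1,\dots,w_k$ its \emph{children}. In both cases the function is infinite below its index.

Let $\T_R$ be the set of pointwise minima of $R$ depth functions, repetitions allowed. For two functions $w',w$ put
$$[w'\prec w]:=\{k<\omega:w'(k)<w(k)\text{ or }w(k)=\infty\}.$$
This set grows when $w$ is increased or $w'$ is decreased.

\begin{defi}
Let $R,N\in\N$ and $\ep>0$. A vector $y\in X$ is \emph{$(R,N,\ep)$-rigid on $S\subseteq\omega$} if there is $w\in\T_R$ such that
$$\varphi_y(S\cap[w'\prec w])<\ep\quad\text{for every $w'\in\T_N$}.$$
When $S=\omega$ we omit it.
\end{defi}

\begin{lem}\label{rigid}
For all $V\in\E$ and $\ep>0$ there are $W\le V$ and $R\in\N$ such that, for every $N\in\N$, the set of $(R,N,\ep)$-rigid vectors is large below $W$.
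\end{lem}

\begin{proof}
Suppose not. Fix an integer $L>q(4/\ep)^q$, and let $V_0:=V$ and $R_0:=1$. Given $V_a$ and $R_a$, there are $N_a\in\N$ and $V_{a+1}\le V_a$ such that the vectors which are not $(R_a,N_a,\ep)$-rigid form an asymptotic set below $V_{a+1}$. By Corollary \ref{transfer}, the vectors which are not $(R_a,N_a,\ep/2)$-rigid form a large set below $V_{a+1}$. Put $R_{a+1}:=R_a+N_a$.

The $L$ sets obtained for $a<L$ are all large below $V_L$. So there is $y\in U_{R_L}$ which is not $(R_a,N_a,\ep/2)$-rigid for any $a<L$. Since $\mu_y$ is a finite measure, \eqref{compare} and \eqref{agree} give a finite set $S\subseteq[R_L,\infty)$ with $\varphi_y(\omega\setminus S)<\ep/4$.

As $R_L\ge2$, repeated use of (T2) with $k=2$ produces a depth function which is finite on $S$. Among the members of $\T_{R_L}$ which are finite on $S$, let $w^*$ minimize
$$H(w):=\sum_{k\in S}w(k)\,\mu_y(\{k\}).$$
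The minimum exists because $H$ takes finitely many values below any bound. By (T2) with $k=R_L$, there is $w_0\in\T=\T_{R_0}$ which equals $w^*+1$ on $S$.

Suppose $a<L$ and $w_a\in\T_{R_a}$ is finite on $S$. By the choice of $y$ there is $w'\in\T_{N_a}$ with $\varphi_y([w'\prec w_a])\ge\ep/2$, and hence $\varphi_y(S\cap\{w'<w_a\})\ge\ep/4$. Then $w_{a+1}:=\min\{w_a,w'\}$ lies in $\T_{R_{a+1}}$, and \eqref{compare} gives $H(w_{a+1})\le H(w_a)-(\ep/4)^q/q$. After $L$ steps we have $w_L\in\T_{R_L}$ with
$$H(w_L)\le H(w^*)+1-L(\ep/4)^q/q<H(w^*),$$
a contradiction.
\end{proof}

\section{The proofs of Theorems \ref{main} and \ref{hilbert}}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemma \ref{rigid} there are $V_1\in\E$ and $R\in\N$ such that, for every $N$, the $(R,N,c/4)$-rigid vectors form a large set below $V_1$. Choose $L\in\N$ with $RK(2c/L)^{1/q}\le c/4$, and put
$$\ep:=\frac{c}{12L},\qquad t_a:=c\Big(1-\frac aL\Big)\quad(a<L).$$
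Lemma \ref{cut} remains true when $M$ is increased, so we may fix one $M$ which works for $\ep$ and all the $t_a$. By Lemma \ref{rigid} again, there are $V_2\le V_1$ and $R'\in\N$ such that, for every $N$, the $(R',N,\ep/M)$-rigid vectors form a large set below $V_2$.

For $a<L$ and $\eta>0$, let $P_a(\eta)$ be the set of $y\in X$ for which there is $n\in\N$ such that
$$|m_y([n,\infty))-t_a|<\eta\quad\text{and}\quad\text{$y$ is $(MR',Rn,\eta)$-rigid on $[n,\infty)$}.$$
We claim that $P_a(2\ep)$ is asymptotic below $V_2$. Given $V\le V_2$, take $n$ from Lemma \ref{cut} for $t_a$. Apply that lemma to the set $U$ of $(R',Rn,\ep/M)$-rigid vectors, obtaining $y\in VX$ and $z_1,\dots,z_M\in U$. Let $w\in\T_{MR'}$ be the minimum of the functions which witness the rigidity of the $z_r$. For every $w'\in\T_{Rn}$,
$$\varphi_y([n,\infty)\cap[w'\prec w])\le\sum_{r=1}^M\varphi_{z_r}([w'\prec w])+\ep<2\ep.$$
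Thus $y\in P_a(2\ep)$, which proves the claim.

By Corollary \ref{transfer}, each $P_a(3\ep)$ is large below $V_2$. Hence there is a single vector $y$ which lies in $P_a(3\ep)$ for all $a<L$ and is also $(R,LMR',c/4)$-rigid. Let $n_a\in\N$ and $w_a\in\T_{MR'}$ witness that $y\in P_a(3\ep)$. Let $w=\min\{u_1,\dots,u_R\}$, with $u_r\in\T$, witness the last property. Put $\overline w:=\min_{a<L}w_a\in\T_{LMR'}$, so that
\begin{equation}\label{last}
\varphi_y([\overline w\prec w])<c/4.
\end{equation}

Since $6\ep<c/L$, we have $n_0<\dots<n_{L-1}$. Let $n_L:=\infty$ and $I_a:=[n_a,n_{a+1})$. Superadditivity gives $m_y(I_a)\le c/L+6\ep\le2c/L$, so $\varphi_y(I_a)\le c/4R$ by \eqref{compare}. Call $I_a$ \emph{exceptional} if it contains the index of some $u_r$. There are at most $R$ exceptional intervals, so $\varphi_y$ of their union is at most $c/4$.

Suppose $I_a$ is not exceptional. Let $w_a'\in\T_{Rn_a}$ be the minimum of all children of those $u_r$ whose index is less than $n_a$; if there are no such children, let $w_a'$ be any depth function. Consider $k\in I_a$ with $w(k)<\infty$, say $w(k)=u_r(k)$. The index of $u_r$ is at most $k$ and is not in $I_a$, so it is less than $n_a$. In particular it differs from $k$, so $u_r$ comes from (T2), and $w_a'(k)\le w(k)-1$. This shows that $I_a\subseteq[w_a'\prec w]$. Outside $[w_a'\prec w_a]$ we have $\overline w\le w_a\le w_a'$. Therefore
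$$I_a\subseteq[\overline w\prec w]\cup\big([n_a,\infty)\cap[w_a'\prec w_a]\big),$$
and $\varphi_y$ of the second set on the right is less than $3\ep$.

The intervals $I_a$ cover $[n_0,\infty)$. Using \eqref{compare} and \eqref{last}, we conclude that
$$\frac{3c}4\le c-3\ep<m_y([n_0,\infty))\le\varphi_y([n_0,\infty))\le\frac c4+\frac c4+3L\ep=\frac{3c}4,$$
which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $X$ is $\E$-oscillation stable, and renorm $E$ as in Section 2. Then (A) holds, and (C) holds with $\D=\E$. We show that (B) holds after a translation.

Let $I$ be the set of coordinates which are constant on $X$, and let $o:=x\one_I$ for any $x\in X$. We claim that every $V\in\E$ fixes $o$. If $i\in\supp o$, then $(Vx)(i)=o(i)\ne0$ for all $x\in X$. As $V$ is disjoint, there are $j$ and $\alpha\ne0$ such that $(Vx)(i)=\alpha x(j)$ for all $x\in E$. So $j\in I$ and $(Vo)(i)=o(i)$. Thus $u:=Vo-o$ is disjoint from $o$, and $V^{n+1}o=V^no+V^nu$ is a disjoint sum for every $n$. By \eqref{lower},
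$$K^q\|o\|^q\ge\|V^no\|^q\ge nK^{-q}\|u\|^q$$
for all $n$, so $u=0$.

Replacing $X$ by $X-o$, we may assume that every coordinate which is constant on $X$ vanishes there. By Lemma \ref{bounded} we may also assume that $X$ lies in the unit ball. Fix $x_0\in X$, and let $i<\omega$, $\ep>0$ and $V\in\E$ be given. The set $F:=\{j:|x_0(j)|\ge\ep/2K\}$ is finite, and no coordinate in $F$ is constant on $X$. Choose $\gamma\in(0,\ep/2)$ such that every coordinate in $F$ has oscillation greater than $\gamma/\ep$ on $X$.

By (A) there is $W\le V$ such that the $i$th coordinate has oscillation less than $\gamma$ on $WX$. Suppose $|y(i)|\ge\ep$ for some $y\in WX$. Then $(Wx)(i)=\alpha x(j)$ for all $x$, for some $j$ and some $\alpha$ with $\ep\le|\alpha|\le K$. Since $|\alpha x_0(j)|\ge\ep-\gamma$, we have $j\in F$. But the $j$th coordinate has oscillation at most $\gamma/\ep$ on $X$, a contradiction. So $|y(i)|<\ep$ on $WX$. Hence (B) holds, contrary to Proposition \ref{key}.
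\end{proof}

\begin{proof}[Proof of Theorem \ref{hilbert}]
If $X$ is unbounded, then each isometric copy of $X$ is unbounded and well-chained, and $f(x):=\sin\|x\|$ works. So assume $X$ is bounded.

Let $i_0$ be the first coordinate which does not vanish identically on $X$. Deleting the earlier coordinates, we may assume $i_0=0$. Take $x\in X$ with $x(0)\ne0$. The vector $0$ and each of the vectors $x(0)e_i$ are weak limits of spreads of $x$. So the closed affine hull of $X$ is $\ell_2$, and every isometry from $X$ into $X$ extends to an affine isometry $g$ from $\ell_2$ into $\ell_2$.

Every non-empty bounded subset of $\ell_2$ lies in a unique closed ball of least radius. Let $o$ and $\rho$ be the centre and radius of this ball for $X$. The least radius for $gX$ is also $\rho$, as one sees by projecting onto the range of $g$. Since $gX$ lies in the balls of radius $\rho$ about both $o$ and $g(o)$, we have $g(o)=o$. This applies to the shift $S:e_i\mapsto e_{i+1}$, so $o=0$. Thus every such $g$ is linear.

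Let $\E$ be the semigroup of linear isometries $V$ of $\ell_2$ into itself with $VX\subseteq X$. We have shown that the isometric copies of $X$ in $X$ are exactly the sets $VX$. So (A) holds if the theorem fails. Condition (B) holds because $VS^n\le V$ and
$$(VS^nx)(i)=\langle x,(S^*)^nV^*e_i\rangle\to0\quad\text{uniformly on $X$.}$$
For (C), let $\D$ consist of all disjoint linear isometries. Given $V\in\E$ and $\ep>0$, the sequence $(Ve_i)$ is normalized and weakly null. So there are $n_0<n_1<\dots$ and a normalized block sequence $(b_i)$ with $\sum_i\|Ve_{n_i}-b_i\|<\ep$. Define $We_i:=Ve_{n_i}$ and $De_i:=b_i$. Then $\|W-D\|<\ep$, and $W\le V$ because $X$ is closed under spreads. This contradicts Proposition \ref{key}.
\end{proof}

For $1\le p<\infty$ and $p\ne2$, every linear isometry of $\ell_p$ into itself is disjoint \cite{L}. So in these spaces no symmetry of $X$ is required.

\begin{cor}
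Let $1\le p<\infty$, $p\ne2$, and let $X\subseteq\ell_p$ be connected with at least two points. Then there are a bounded Lipschitz $f:X\to\R$ and $\ep>0$ such that $\osc(f,VX)\ge\ep$ for every linear isometry $V:\ell_p\to\ell_p$ with $VX\subseteq X$.
\end{cor}

Finally, we recover Theorem \ref{os}. Apply Theorem \ref{main} to $X=S_{\ell_p}$ and the semigroup of all operators which send the basis to a normalized block sequence. This gives a Lipschitz function whose oscillation on the sphere of every block subspace is at least some fixed $\ep>0$. Every infinite-dimensional subspace contains arbitrarily small perturbations of block sequences, so the same bound holds on its sphere.

\end{document}
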